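# Curvature-dimension without non-branching: equivalence of the definitions and the Lévy–Gromov inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\in\mathbb R$ and $1<N<\infty$. We prove that Kell's condition $\mathsf{CD}_p(K,N)$ does not depend on $p\in(1,\infty)$, and that its Sturm, Lott–Villani, reduced and entropic versions are all equivalent. We also prove the sharp Lévy–Gromov–Milman isoperimetric inequality in every $\mathsf{CD}(K,N)$ space of finite diameter. These results were previously known only for essentially non-branching spaces. We make no assumption on branching.

## 1. Introduction

Throughout, $(X,d)$ is a proper geodesic space and $m$ is a Radon measure with full support. We fix $K\in\mathbb R$ and $1<N<\infty$, and put $n=N-1$.

Geodesics are minimizing, have constant speed, and are parametrized on $[0,1]$. We write $|\gamma|=d(\gamma_0,\gamma_1)$ and $e_t\gamma=\gamma_t$. A *plan* is a finite measure $\Pi$ on geodesics. Its mass is $|\Pi|$ and its marginals are $\Pi_t=(e_t)_\#\Pi$. It is *$p$-optimal* if it minimizes $\int|\gamma|^p\,d\Pi$ among plans with the same $\Pi_0$ and $\Pi_1$.

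The distortion coefficients are
$$\sigma^t_{K,N}(\theta)=\frac{\sin(t\theta\sqrt{K/N})}{\sin(\theta\sqrt{K/N})},\qquad \tau^t_{K,N}=t^{1/N}(\sigma^t_{K,n})^{n/N}.$$
The quotient is read as $t$ if $K\theta^2=0$, with $\sinh$ if $K<0$, and as $+\infty$ if $K\theta^2\ge N\pi^2$. Recall that $\log\sigma^t_{K,N}(\theta)$ is an increasing convex function of $K\theta^2/N$. Hence $(\sigma^t_{K,N}/t)^N$ is nonincreasing in $N$, and $\tau^t_{K,N}\ge\sigma^t_{K,N}$. We abbreviate $\tau^t=\tau^t_{K,N}$.

### The conditions

Let $1<p<\infty$. Each of the next four conditions asks that any two probability measures $\rho_0m,\rho_1m$ with finite $p$-th moments be joined by a $p$-optimal plan $\Pi$, with $\Pi_t=\rho_tm$, that satisfies the stated inequality for all $t\in(0,1)$.

* $\mathsf{CD}_p(K,N)$ ([St], [Ke], [A+]): for all $N'\ge N$,
$$\int\rho_t^{1-1/N'}dm\ge\int\Big[\tau^{1-t}_{K,N'}(|\gamma|)\rho_0(\gamma_0)^{-1/N'}+\tau^{t}_{K,N'}(|\gamma|)\rho_1(\gamma_1)^{-1/N'}\Big]d\Pi .$$
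The case $p=2$ is the classical $\mathsf{CD}(K,N)$.

* $\mathsf{CD}^*_p(K,N)$ ([BS]): the same, with $\sigma_{K,N'}$ in place of $\tau_{K,N'}$.

* $\mathsf{CD}^e_p(K,N)$ ([EKS]): for endpoints of finite entropy,
$$U_t\ge\sigma^{1-t}_{K,N}(\Theta)U_0+\sigma^t_{K,N}(\Theta)U_1,$$
where $U_t=\exp(-\frac1N\int\rho_t\log\rho_t\,dm)$ and $\Theta^2=\int|\gamma|^2d\Pi$.

* $\mathsf{LV}_p(K,N)$: for all concave nondecreasing $F:[0,\infty)\to[0,\infty)$ and all $\vartheta\in(0,1)$,
$$\int F(\rho_t^{-1/N})\,d\Pi_t\ge\int\Big[(1-\vartheta)F\Big(\frac{\tau^{1-t}(|\gamma|)}{1-\vartheta}\rho_0(\gamma_0)^{-1/N}\Big)+\vartheta F\Big(\frac{\tau^{t}(|\gamma|)}{\vartheta}\rho_1(\gamma_1)^{-1/N}\Big)\Big]d\Pi. \tag{1.1}$$
The case $\vartheta=t$, $F(v)=-v^NU(v^{-N})$ is the Lott–Villani inequality for $U\in\mathcal{DC}_N$ ([LV]), which defines Kell's strong $\mathsf{CD}_p$ condition. Functions $F$ with negative values are obtained by adding constants and approximating.

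We add a Brunn–Minkowski inequality along optimal geodesics, similar to the one in [MPR].

* $\mathsf B_p(K,N)$: let $\mu_0,\mu_1$ be compactly supported measures of equal positive mass, with $V_i\mu_i\le m$ for constants $V_i>0$. Let $H$ be a $\sigma$-compact set of geodesics that carries every $p$-optimal plan from $\mu_0$ to $\mu_1$. Then, for $0<t<1$,
$$m(e_tH)\ge\mu_0(X)\inf_{\gamma\in H}\Big(\sigma^{1-t}_{K,N}(|\gamma|)V_0^{1/N}+\sigma^t_{K,N}(|\gamma|)V_1^{1/N}\Big)^N. \tag{1.2}$$

Each of the first four conditions implies $\mathsf B_p$, and for $\mathsf{LV}_p$ the case $\vartheta=t$ suffices. Indeed, by Jensen's inequality, $\int\rho_t^{1-1/N}dm$ and $U_t$ are both at most $m(e_tH)^{1/N}$. For the same reason, $\mathsf{CD}_p$ gives (1.2) with $\tau$ in place of $\sigma_{K,N}$.

### Results

**Theorem A.** *If $(X,d,m)$ satisfies one of the five conditions for one $p\in(1,\infty)$, then it satisfies all five, with the same $K$ and $N$, for every $p\in(1,\infty)$.*

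Fix $D<\infty$. A *model density* is a probability density $J$ on an interval of length at most $D$, positive in its interior, with $(J^{1/n})''+\frac KnJ^{1/n}=0$. E. Milman's model profile [Mi] is
$$\mathcal I_{K,N,D}(v)=\inf\Big\{J(s):\ J\text{ a model density},\ \int_{-\infty}^sJ=v\Big\}.$$
For $K=N-1$ and $D=\pi$, it is the isoperimetric profile of the density $c\sin^{N-1}$ on $[0,\pi]$. When $N$ is an integer, this is the profile of the round sphere.

Put $E^r=\{d(\cdot,E)<r\}$ and $m^+(E)=\liminf_{r\downarrow0}m(E^r\setminus E)/r$.

**Theorem B.** *Let $(X,d,m)$ satisfy $\mathsf{CD}(K,N)$, with $m(X)=1$ and $\operatorname{diam}X\le D$. Then every Borel set $E$ with $0<m(E)<1$ satisfies*
$$m^+(E)\ge\mathcal I_{K,N,D}(m(E)).$$

The model intervals show that this is sharp.

**Corollary C.** *If $N>2$, $m(X)=1$ and $X$ satisfies $\mathsf{CD}(N-1,N)$, then every Lipschitz function $f$ satisfies the sharp Sobolev inequality*
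$$\|f\|_{2N/(N-2)}^2\le\|f\|_2^2+\tfrac4{N(N-2)}\big\||\nabla f|\big\|_2^2 .$$

*Proof.* Perimeter is the $L^1$-relaxation of $m^+$ [ADG], so Theorem B also holds for perimeter. By [NV, Theorem 1.1], monotone rearrangement onto $([0,\pi],c\sin^{N-1})$ then does not increase the Dirichlet energy. On that interval the inequality is classical [BGL, §6.8]. ∎

### Previous results

Kell [Ke] introduced $\mathsf{CD}_p$ and derived it, for every $p$, from weighted Ricci bounds on smooth Finsler manifolds. The best known forms of the results above all exclude branching.

* Akdemir, Cavalletti, Colinet, McCann and Santarcangelo [A+] proved $\mathsf{CD}_p\Leftrightarrow\mathsf{CD}_q$ for probability spaces that are both $p$- and $q$-essentially non-branching.
* For essentially non-branching spaces, Erbar, Kuwada and Sturm [EKS] proved $\mathsf{CD}^e\Leftrightarrow\mathsf{CD}^*$. Cavalletti and Milman [CMi] proved $\mathsf{CD}^*\Leftrightarrow\mathsf{CD}$, and Li [Li] extended this to infinite measures. Magnabosco, Portinale and Rossi [MPR] added a strong Brunn–Minkowski inequality to the list.
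* Cavalletti and Mondino [CMo] proved Theorem B and Corollary C for essentially non-branching spaces. Fathi and Violo [FV] recently noted that Corollary C was known only under this assumption.

Without that assumption, a sharp isoperimetric inequality was known in the noncompact setting of $\mathsf{CD}(0,N)$ spaces with Euclidean volume growth [BK].

Essential non-branching already fails for $(\mathbb R^2,\|\cdot\|_\infty)$, and it is not stable under measured Gromov–Hausdorff convergence. It cannot always be removed: the local-to-global theorem of [CMi] is false without it [R2]. Accordingly, all our hypotheses are global. We do not treat $N=\infty$.

### Method

The known proofs disintegrate $m$ along disjoint geodesics. We instead regard the optimal geodesics as a flow network with capacity $m$. Two optimal geodesics that meet can be spliced. This allows us to use Hall's theorem and linear duality to turn inequalities for sets into plans that respect the capacity (§2).

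For Theorem B, we prove a Heintze–Karcher inequality for an extremal pair of sets at distance $r$ (§4). This follows the variational scheme of Gromov [Gr] and Milman [Mi]. For Theorem A, we combine the network lemmas with the change of variables and the third-order estimate discovered in [CMi] and extended in [A+] (§§5–6). We reprove the forms of these that we need.

All sets below are analytic, hence measurable. Couplings are lifted to plans by measurable selection. We will use the following case of equality in Hölder's inequality: for $x_0,x_1>0$ and $0<t<1$,
$$\max_{\substack{\alpha_0,\alpha_1>0\\(1-t)\alpha_0+t\alpha_1=1}}\Big(((1-t)\alpha_0)^{1/N}x_0^{n/N}+(t\alpha_1)^{1/N}x_1^{n/N}\Big)^N=(x_0+x_1)^n. \tag{1.3}$$

## 2. Networks of optimal geodesics

This section uses no curvature assumption. Fix $q\in(1,\infty)$.

Let $A,B\subset X$ be compact, and let $\varphi\in C(A)$ and $\psi\in C(B)$ satisfy $\psi(y)-\varphi(x)\le d(x,y)^q$. We call the compact set
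$$G=\{\gamma:\ \gamma_0\in A,\ \gamma_1\in B,\ \psi(\gamma_1)-\varphi(\gamma_0)=|\gamma|^q\}$$
a *web*. Every plan on a web is $q$-optimal. By Kantorovich duality, every compactly supported $q$-optimal plan lives on a web. The time reversal of a web is a web. So is
$$G(A',B')=\{\gamma\in G:\gamma_0\in A',\ \gamma_1\in B'\}$$
when $A'$ and $B'$ are compact.

Put $\Phi(\cdot,0)=\varphi$ and, for $t>0$,
$$\Phi(x,t)=\min_{a\in A}\big(\varphi(a)+t^{1-q}d(a,x)^q\big).$$
The triangle inequality and convexity give
$$\Phi(y,t)-\Phi(x,s)\le(t-s)^{1-q}d(x,y)^q\qquad(s<t). \tag{2.1}$$
Since $\Phi(\cdot,1)\ge\psi$ on $B$, it follows that
$$\Phi(\gamma_t,t)=\varphi(\gamma_0)+t|\gamma|^q\qquad(\gamma\in G). \tag{2.2}$$

**Lemma 1 (splicing).** *Let $\gamma,\gamma'\in G$. Suppose that either $s=t$ and $\gamma_s=\gamma'_s$, or $s<t$ and equality holds in (2.1) for $x=\gamma_s$, $y=\gamma'_t$. Then the curve $\eta$ that follows $\gamma$ on $[0,s]$, any geodesic from $\gamma_s$ to $\gamma'_t$ on $[s,t]$, and $\gamma'$ on $[t,1]$ belongs to $G$.*

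*Proof.* By (2.2), $\int_0^1|\dot\eta|^q=\psi(\eta_1)-\varphi(\eta_0)\le d(\eta_0,\eta_1)^q$. So $\eta$ is a constant-speed geodesic and equality holds. ∎

In particular, for $0<t<1$, the point $\gamma_t$ determines the length of $\gamma\in G$.

Lemma 1 also shows that the restrictions of members of $G$ to $[s,t]$ form a web after rescaling time. Its potentials are $(t-s)^{q-1}\Phi(\cdot,s)$ on $e_sG$ and $(t-s)^{q-1}\Phi(\cdot,t)$ on $e_tG$. If $[s,t]\ne[0,1]$, the same holds for the members of $G$ whose lengths lie in a given closed set.

Let $\Pi$ be a plan on $G$. Any plan on the restricted web with end marginals $\Pi_s,\Pi_t$ can be glued to the two outer parts of $\Pi$. We call this *rerouting $\Pi$ on $[s,t]$*. The result is a plan on $G$, and the laws of $\gamma|_{[0,s]}$ and of $\gamma|_{[t,1]}$ are unchanged.

The next observation is familiar from [CMo].

**Lemma 2.** *Let $u$ be 1-Lipschitz and let $g$ be an increasing affine function. Suppose a compactly supported plan is concentrated on geodesics satisfying*
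$$u(\gamma_1)-u(\gamma_0)=|\gamma|,\qquad u(\gamma_1)=g(u(\gamma_0)).$$
*Then so is every $p$-optimal plan with the same end marginals, for every $p>1$.*

*Proof.* We always have $|\gamma|\ge|u(\gamma_1)-u(\gamma_0)|$. On the line, the monotone coupling is the unique minimizer for the cost $|a-b|^p$. The given plan attains both resulting lower bounds, so every optimal plan attains them too. ∎

For $\Gamma\subset X\times X$, write $\Gamma(S)=\{y:(x,y)\in\Gamma\text{ for some }x\in S\}$.

**Lemma 3.** *Let $\Gamma$ be compact, and let $\nu_0,\nu_1$ be compactly supported finite measures.*

(a) *If $\nu_0(S)\le\nu_1(\Gamma(S))$ for all compact $S$, then some measure on $\Gamma$ has first marginal $\nu_0$ and second marginal at most $\nu_1$.*

(b) *Among the Borel subsets of a given Borel set, $\mathcal D(S)=\nu_0(S)-\nu_1(\Gamma(S))$ attains its maximum at a $\sigma$-compact set.*

*Proof.* Part (a) is the Hall–Strassen theorem [Str]. To equalize the masses, add one source point related to every target.

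For (b), note that $\mathcal D(S\cap S')+\mathcal D(S\cup S')\ge\mathcal D(S)+\mathcal D(S')$. Choose $S_j$ within $2^{-j}$ of the supremum. Then $S_j\cap\dots\cap S_k$ is within $2^{1-j}$ of it, and hence so is $\bigcap_{k\ge j}S_k$. The increasing union of these intersections is a maximizer. So is any $\sigma$-compact subset of it of full $\nu_0$-measure. ∎

The next lemma converts inequalities for sets into a plan.

**Lemma 4 (rerouting).** *Let $G$ be a web, $0<t<1$, and $\nu$ a finite measure on $e_tG$. Let $\mathcal P\neq\emptyset$ be the set of plans on $G$ with two given end marginals. Let $J(\gamma)\ge0$ be a continuous function of $(|\gamma|,a(\gamma_0),b(\gamma_1))$, where $a,b$ are Borel functions with values in a compact interval. Suppose that*
$$\int_{G(A',B')}J\,d\Pi\le\nu\big(e_tG(A',B')\big) \tag{2.3}$$
*for all $\Pi\in\mathcal P$ and all compact $A',B'$. Then $(J\Pi)_t\le\nu$ for some $\Pi\in\mathcal P$.*

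*Proof.* The set $\mathcal P$ is compact and convex. The map $\Pi\mapsto(J\Pi)_t$ is weakly continuous on it, by Lusin's theorem for the fixed marginals. By the Hahn–Banach theorem, it suffices to find, for each continuous $h\ge0$, a plan $\Pi\in\mathcal P$ with $\int J\,h(\gamma_t)\,d\Pi\le\int h\,d\nu$.

Choose $\Pi\in\mathcal P$ minimizing the *unweighted* integral $\int h(\gamma_t)\,d\Pi$. This is a transport problem for the lower semicontinuous cost
$$(x,y)\mapsto\min\{h(\gamma_t):\gamma\in G,\ \gamma_0=x,\ \gamma_1=y\}\in[0,\infty].$$
Given $\varepsilon>0$, Kantorovich duality [V, Theorem 5.10] provides continuous $\alpha,\beta$ such that
$$\alpha(\gamma_0)+\beta(\gamma_1)\le h(\gamma_t)\ \text{ on }G,\qquad\int\big[h(\gamma_t)-\alpha(\gamma_0)-\beta(\gamma_1)\big]d\Pi\le\varepsilon .$$

For $s\in\mathbb R$, put $G_s=G(\{\alpha\ge s\},\{\beta\ge-s\})$. If $x\in e_tG_s\cap e_tG_{s'}$, splicing at $x$ gives $h(x)\ge s'-s$. Hence the set $\{s:x\in e_tG_s\}$ has diameter at most $h(x)$. By (2.3),
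$$\int J\,\big(\alpha(\gamma_0)+\beta(\gamma_1)\big)_+\,d\Pi=\int_{\mathbb R}\int_{G_s}J\,d\Pi\,ds\le\int_{\mathbb R}\nu(e_tG_s)\,ds\le\int h\,d\nu .$$
Thus $\int J\,h(\gamma_t)\,d\Pi\le\int h\,d\nu+\varepsilon\sup J$. Let $\varepsilon\to0$. ∎

For concave means, it is enough to check (2.3) with constant weights. The proof uses a measure version of the principal partition of a bipartite graph.

**Lemma 5.** *Let $G$ be a web, $0<t<1$, and let $\nu_0,\nu_1,\nu$ be finite measures. Let $M:(0,\infty)^2\to(0,\infty)$ be $C^1$, concave, nondecreasing and 1-homogeneous. Consider the following assertion, for all compact $A',B'$ and all plans $\Pi$ on $G(A',B')$:*
$$a\Pi_0\le\nu_0,\quad b\Pi_1\le\nu_1\quad\Longrightarrow\quad\int M(a(\gamma_0),b(\gamma_1))\,d\Pi\le\nu\big(e_tG(A',B')\big).$$
*If it holds for all positive constants $a,b$, then it holds for all Borel functions $a,b$ bounded away from $0$ and $\infty$.*

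*Proof.* The hypothesis survives if we shrink $G$, $\nu_0$ and $\nu_1$. So we may assume $G=G(A',B')$, $\nu_0=a\Pi_0$ and $\nu_1=b\Pi_1$. Let $\Gamma=(e_0,e_1)G$.

Fix $\kappa>1$ and numbers $\theta_j=\kappa^j\theta_0>0$ with $\theta_0\le a(x)/b(y)\le\theta_k$ for all $x,y$. Put
$$\mathcal D_j(S)=\nu_0(S)-\theta_j\nu_1(\Gamma(S)).$$
Since $\gamma_0\in S$ implies $\gamma_1\in\Gamma(S)$, we have $\mathcal D_k\le0$, and $S_0=e_0G$ maximizes $\mathcal D_0$. By Lemma 3(b), choose successively a $\sigma$-compact maximizer $S_j$ of $\mathcal D_j$ among the subsets of $S_{j-1}$, ending with $S_k=\emptyset$. For $0\le j<k$, put
$$A_j=S_j\setminus S_{j+1},\qquad B_j=\Gamma(S_j)\setminus\Gamma(S_{j+1}).$$

Geodesics starting in $A_j$ end in some $B_i$ with $i\ge j$. By splicing, the sets $e_tG(A_j,B_j)$ are therefore pairwise disjoint. Comparing $S_j$ with $S_{j+1}$, and $S_{j+1}$ with $S_{j+1}\cup S$, gives
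$$\theta_j\nu_1(B_j)\le\nu_0(A_j),\qquad \nu_0(S)\le\theta_{j+1}\nu_1(\Gamma(S)\cap B_j)\quad(S\subset A_j).$$
By Lemma 3(a), some plan on $G(A_j,B_j)$ has first marginal $\nu_0|_{A_j}$ and second marginal at most $\theta_{j+1}\nu_1$. The hypothesis for constants, with inner regularity, yields
$$\nu\big(e_tG(A_j,B_j)\big)\ge M(1,1/\theta_{j+1})\nu_0(A_j)\ge\kappa^{-1}M(1,1/\theta_j)\nu_0(A_j).$$

Let $(f_j,g_j)=\nabla M(1,1/\theta_j)$. By concavity and homogeneity, $g_j$ is nondecreasing in $j$, and $M(a,b)\le f_ja+g_ib$ whenever $i\ge j$. Therefore
$$\int M\,d\Pi\le\sum_j\big(f_j\nu_0(A_j)+g_j\nu_1(B_j)\big)\le\sum_jM(1,1/\theta_j)\nu_0(A_j)\le\kappa\,\nu(e_tG).$$
Let $\kappa\downarrow1$. ∎

## 3. Contraction along a web

From now on, $X$ satisfies $\mathsf B_p(K,N)$ for some $p$. The exponent $q$ of the webs is arbitrary. Part (a) below adapts an approximation from [CH]. For interpolants with bounded density in branching spaces, compare [R1].

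**Lemma 6.** *For each bounded set $X_0$ there is $\Lambda>0$ such that every web $G$ whose geodesics lie in $X_0$ has the following properties.*

(a) *$m(e_tG)\ge(1-t)^\Lambda m(e_0G)$ for $0<t<1$.*

(b) *If a plan on $G$ has bounded initial density $\rho_0$, then there is a plan on $G$ with the same end marginals that has densities $\rho_t$ for all $t<1$, with*
$$\|\rho_t\|_\infty\le(1-t)^{-\Lambda}\|\rho_0\|_\infty,\qquad\lim_{t\to0}\|\rho_t-\rho_0\|_{L^1(m)}=0 .$$

*Proof.* (a) Choose $\Lambda$ so that $\sigma^{1-t}_{K,N}(\theta)^N\ge(1-t)^\Lambda$ for all $t$ and all $\theta\le\operatorname{diam}X_0+1$. Let $Z_t(E,y)$ be the set of time-$t$ points of geodesics from $E$ to $y$. Apply (1.2) to $m|_E$ and a multiple of $m$ on a ball shrinking to $y$. This gives
$$m(Z_t(E,y))\ge(1-t)^\Lambda m(E)$$
for $y\in X_0$ and compact, hence also Borel, sets $E\subset X_0$.

On $e_0G$ we have $\varphi=\max_{y\in e_1G}(\psi(y)-d(\cdot,y)^q)$. Take a finite $\varepsilon$-net $(y_j)$ of $e_1G$. Choose numbers $\psi_j$ within $\varepsilon$ of $\psi(y_j)$ such that no two of the functions $\psi_j-d(\cdot,y_j)^q$ agree on a set of positive measure. This excludes only countably many values of each difference $\psi_i-\psi_j$.

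Let $E_j\subset e_0G$ be the set where the $j$-th function is the unique largest one. Apply Lemma 1 to the web with potentials $\max_j(\psi_j-d(\cdot,y_j)^q)$ and $(\psi_j)$. It shows that the sets $Z_t(E_j,y_j)$ are disjoint. So their union has measure at least $(1-t)^\Lambda m(e_0G)$. By compactness, this union lies in any given neighbourhood of $e_tG$ when $\varepsilon$ is small.

(b) Fix $t$. By (a), Lemma 4 applies with $J=(1-t)^\Lambda/(\rho_0(\gamma_0)+\varepsilon)$ and $\nu=m|_{e_tG}$. The resulting plan satisfies $\rho_t\,\mathbb E[J\mid\gamma_t]\le1$. By Jensen's inequality,
$$\rho_t(\gamma_t)\le(1-t)^{-\Lambda}\,\mathbb E[\rho_0(\gamma_0)+\varepsilon\mid\gamma_t].$$
Letting $\varepsilon\to0$, we obtain a plan with
$$\|\rho_t\|_\infty\le(1-t)^{-\Lambda}\|\rho_0\|_\infty,\qquad \|\rho_t\|_2^2\le(1-t)^{-\Lambda}\|\rho_0\|_2^2 .$$

Repeating this on $[t,1]$ gives both bounds at all times of any finite grid in $[0,1)$, because the factors multiply. Refine the grid and take a weak limit. By lower semicontinuity, the bounds then hold for all $t<1$. The second bound and weak convergence imply that $\rho_t\to\rho_0$ in $L^2$, hence in $L^1$. ∎

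Suppose that $\Pi_s$ and $\Pi_t$ have bounded densities, and let $s<t_*<t$. Reroute by (b) on $[s,t_*]$, and by its time reversal on $[t_*,t]$. The new plan has locally uniformly bounded densities on $[s,t]\setminus\{t_*\}$, and they are $L^1$-continuous at the two ends of $[s,t]$. We call this *regularizing on $[s,t]$*. It preserves any lower bound on the lengths.

## 4. Proof of Theorem B

In this section $X$ is as in Theorem B, and $\Lambda$ is the constant of Lemma 6 for $X_0=X$. The Bonnet–Myers theorem [St] gives $K(\operatorname{diam}X)^2\le n\pi^2$. We prove a stronger statement at finite distance.

**Proposition 7.** *Let $A_0,B_0$ be Borel sets of positive measure with $d(A_0,B_0)\ge r>0$, and let $\varepsilon_0>0$. There is a model density $J$ on an interval containing $[0,r]$ such that*
$$\int_{-\infty}^0J\ge(1-\varepsilon_0)m(A_0),\qquad\int_r^\infty J\ge(1-\varepsilon_0)m(B_0).$$

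*Proof.* **Step 1: an extremal pair.** Minimize
$$\Big(\frac{m(A_0)}{m(A)}\Big)^k+\Big(\frac{m(B_0)}{m(B)}\Big)^k$$
over closed sets $A,B$ with $d(A,B)\ge r$. A minimizer exists by Hausdorff compactness and upper semicontinuity of $m$. The minimum is at most $2$. So for large $k$ we have $m(A)\ge(1-\varepsilon_0)m(A_0)$ and $m(B)\ge(1-\varepsilon_0)m(B_0)$. Enlarging the sets, we may assume
$$B=\{d(\cdot,A)\ge r\},\qquad A=\{d(\cdot,B)\ge r\}.$$

Let $-\lambda<0$ be the slope, at $(m(A),m(B))$, of the level curve of the minimized function. Given $T\subset X\setminus B$, put $S=\{x\in A:d(x,T)<r\}$. The pair $(A\setminus S,B\cup\overline T)$ is a competitor. Hence
$$m(T)\le(\lambda+o(1))\,m(S)\qquad\text{as }m(S)\to0. \tag{4.1}$$
The same holds with $A,B$ interchanged and $\lambda$ replaced by $1/\lambda$.

**Step 2: level measures.** Put $u=d(\cdot,A)$. Write $x\preceq y$ if $u(y)-u(x)=d(x,y)$. This is a closed transitive relation. Let
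$$P(T)=\{x:x\preceq y\text{ for some }y\in T\}.$$
The geodesics from one compact set to their nearest points in another form a web. So for compact $T\subset\{u\in I\}$ and $0<\kappa<1$, Lemma 6(a) gives
$$m\big(P(T)\cap\{u\in\kappa I\}\big)\ge\kappa^\Lambda m(T). \tag{4.2}$$

Averaging over $\kappa$ shows that $u_\#m$ is absolutely continuous on $(0,\infty)$. In particular, $\max u>r$. Disintegrate $m|_{\{u>0\}}=\int m_s\,ds$, with $m_s$ concentrated on $\{u=s\}$, and put $f(s)=m_s(X)$.

Call a level $s>0$ *good* if $|I|^{-1}m|_{\{u\in I\}}\to m_s$ weakly as closed intervals $I\ni s$ shrink to $s$. Almost every level is good. For good levels $s'<s$ and compact $T\subset\{u=s\}$,
$$m_s(T)\le(s/s')^\Lambda\,m_{s'}(P(T)). \tag{4.3}$$
To see this, apply (4.2) with $\kappa=s'/s$ to the part of a closed neighbourhood of $T$ where $u\in[s,s+\varepsilon]$. Divide by $\varepsilon$, let $\varepsilon\to0$, and then shrink the neighbourhood. Since $m$ has full support, (4.3) shows that $f(s)>0$ at every good level $s<\max u$.

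We claim that for good levels $\delta<r<h$ and compact $T\subset\{u=h\}$,
$$m_h(T)\le\lambda\Big(\frac h{r-\delta}\Big)^\Lambda m_\delta(P(T)). \tag{4.4}$$
Let $T_0=P(T)\cap\{u=r\}$ and $T_\varepsilon=P(T)\cap\{r-\varepsilon\le u<r\}$. By (4.3),
$$m(T_\varepsilon)\ge\varepsilon\Big(\frac{r-\varepsilon}h\Big)^\Lambda m_h(T).$$
Each point of $T_\varepsilon$ is within $\varepsilon$ of $T_0$. So the set $S$ associated with $T_\varepsilon$ in (4.1) is contained in
$$S_\varepsilon=\{x\in A:d(x,T_0)\le r+\varepsilon\}.$$
Move $S_\varepsilon$ a fraction $t=\delta/r$ of the way to its nearest points in $T_0$. The resulting points have $u\in[\delta-(1-t)\varepsilon,\delta+t\varepsilon]$. As $\varepsilon\to0$, they accumulate only on $P(T)$. By Lemma 6(a),
$$\limsup_{\varepsilon\to0}\frac{m(S_\varepsilon)}{\varepsilon}\le(1-\delta/r)^{-\Lambda}m_\delta(P(T)).$$
Now (4.1) gives (4.4). Both (4.3) and (4.4) extend to $\sigma$-compact $T$.

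**Step 3: thin slabs.** Given good levels $\delta<h<s<\max u$ and a number $\theta>0$, put
$$t=\frac{h-\delta}{s-\delta},\qquad M=\big(\sigma^{1-t}_{K,n}(s-\delta)+\sigma^t_{K,n}(s-\delta)\,\theta^{1/n}\big)^n .$$
By (1.3), there are $\alpha_0,\alpha_1>0$ with $(1-t)\alpha_0+t\alpha_1=1$ and
$$M=\big(\tau^{1-t}(s-\delta)\,\alpha_0^{1/N}+\tau^t(s-\delta)\,(\alpha_1\theta)^{1/N}\big)^N .$$
For small $\varepsilon>0$, define
$$\Gamma=\{(x,y):x\preceq y,\ u(x)=\delta+\alpha_0\xi,\ u(y)=s+\alpha_1\xi\text{ for some }\xi\in[0,\varepsilon]\}.$$
Let $\nu_0=m/\alpha_0$ on the bottom slab $\{\delta\le u\le\delta+\alpha_0\varepsilon\}$. Let $\nu_1=m/(\alpha_1\theta)$ on the top slab $\{s\le u\le s+\alpha_1\varepsilon\}$.

For a $\sigma$-compact subset $R$ of the top slab, let $Z(R)$ be the set of time-$t$ points of geodesics with endpoints in $\Gamma\cap(X\times R)$. These points lie at the levels $h+\xi$. Suppose that $\pi$ is a measure on $\Gamma\cap(X\times R)$ with marginals at most $\nu_0$ and $\nu_1$. By Lemma 2 and the $\tau$-version of (1.2),
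$$m(Z(R))\ge(M-o(1))\,|\pi|\qquad(\varepsilon\to0), \tag{4.5}$$
uniformly in $R$ and $\pi$.

**Step 4: propagation.** Let $Y$ solve
$$Y''+\tfrac KnY=0,\qquad Y(0)=1,\qquad Y(r)=\lambda^{1/n}.$$
It exists and is positive on $[0,r]$, because $Kr^2<n\pi^2$. Fix $s_*\in(r,\max u)$ and $\theta>Y(s_*)_+^n$. We claim that there is $\eta>0$ such that
$$m_s(T)\le\theta\,m_\delta(P(T)) \tag{4.6}$$
for all good $\delta<\eta$, all good $s$ with $|s-s_*|<\eta$, and all compact $T\subset\{u=s\}$.

As $(\delta,h,s)\to(0,r,s_*)$, the number $M$ tends to a limit larger than $Y(r)^n=\lambda$. So we can choose a good $h>r$, a small $\eta$, and $\lambda'$ such that, for all $\delta,s$ as above,
$$\lambda\Big(\frac h{r-\eta}\Big)^\Lambda<\lambda'<M .$$
Fix such $\delta,s$, and take $\varepsilon$ small. We first show that $\nu_1(R)\le\nu_0(\Gamma^{-1}R)$ for every Borel subset $R$ of the top slab.

Suppose not. By Lemma 3(b), take a $\sigma$-compact maximizer $R$ of $\nu_1(R)-\nu_0(\Gamma^{-1}R)$. Then $m(R)>0$, so $\nu_0(\Gamma^{-1}R)>0$ by (4.3). For compact $S$, comparing $R$ with $R\setminus\Gamma(S)$ gives
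$$\nu_0(S\cap\Gamma^{-1}R)\le\nu_1(R\cap\Gamma(S)).$$
By Lemma 3(a), some $\pi$ on $\Gamma$ has first marginal $\nu_0|_{\Gamma^{-1}R}$ and second marginal at most $\nu_1|_R$. So (4.5) gives $m(Z(R))>\lambda'\nu_0(\Gamma^{-1}R)$. On the other hand, (4.4) and transitivity of $\preceq$ give
$$m(Z(R))=\int_0^\varepsilon m_{h+\xi}(Z(R))\,d\xi\le\lambda'\int_0^\varepsilon m_{\delta+\alpha_0\xi}(\Gamma^{-1}R)\,d\xi=\lambda'\nu_0(\Gamma^{-1}R).$$
This is a contradiction.

Now let $R$ be the intersection of the top slab with a closed neighbourhood of $T$. Divide the inequality $\nu_1(R)\le\nu_0(\Gamma^{-1}R)$ by $\varepsilon$, let $\varepsilon\to0$, and shrink the neighbourhood. This proves (4.6).

**Step 5: the Heintze–Karcher inequality.** Fix good levels $h<r<s<\max u$, and let $\theta>Y(s)_+^n$. Use Step 3 with a small good $\delta$.

Integrating (4.6) over $\xi$ gives $\nu_1(R)\le\nu_0(\Gamma^{-1}R)$ for all compact $R$. So some $\pi$ on $\Gamma$ has second marginal $\nu_1$ and first marginal at most $\nu_0$. Dividing (4.5) by $\varepsilon$ and letting $\varepsilon\to0$, we obtain $f(h)\ge Mf(s)/\theta$.

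Let $\delta\to0$ and then $\theta\downarrow Y(s)_+^n$. Since $f(s)>0$ and $f(h)<\infty$, we conclude that $Y(s)>0$ and
$$\frac{f(s)}{Y(s)^n}\le\frac{f(h)}{Y(h)^n}.$$
Zeros of $Y$ are simple, so $Y>0$ on $[0,\max u)$.

Let $J=cY^n$, with $c$ chosen so that
$$\int_0^rJ=\int_0^rf=1-m(A)-m(B).$$
Then $f\le J$ almost everywhere on $(r,\max u)$. Write $\max u=r+b$ and $\max d(\cdot,B)=r+a$. Interchanging $A$ and $B$ replaces $Y$ by $Y(r-\cdot)/Y(r)$. So the *same* function $J$ satisfies
$$m(B)\le\int_r^{r+b}J,\qquad m(A)\le\int_{-a}^0J .$$

Finally, $a+r+b\le D$. Indeed, take $x$ with $d(x,B)=r+a$ and $y$ with $u(y)=r+b$. On a geodesic from $x$ to $y$, the point at distance $a$ from $x$ lies in $A$. Hence $d(x,y)\ge a+r+b$.

Decrease $a$ and $b$ until the last two displayed inequalities become equalities. Then $J$ on $[-a,r+b]$ is the required model density. ∎

*Proof of Theorem B.* Let $v=m(E)$, and assume $m^+(E)<\infty$. Let $r\to0$ along a sequence realizing $m^+(E)$. Apply Proposition 7 with $A_0=E$, $B_0=X\setminus E^r$ and $\varepsilon_0=r^2$. Then
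$$\int_0^rJ\le m(E^r\setminus E)+r^2.$$
So some $s\in[0,r]$ has $J(s)\le m^+(E)+o(1)$. The masses on the two sides of $s$ are $v+o(1)$ and $1-v+o(1)$. Shorten one side to make their ratio exactly $v:(1-v)$, and renormalize by a factor $1+o(1)$. This gives $\mathcal I_{K,N,D}(v)\le m^+(E)+o(1)$. ∎

## 5. An $(N-1)$-dimensional inequality on every web

We return to the hypothesis $\mathsf B_p(K,N)$. In this section, $G$ is the set of members of a web, with any exponent $q$, that have length at least a fixed positive number. We show that, after a change of weight, $G$ satisfies an interpolation inequality of dimension $n=N-1$.

### The weight

Let $\Omega=\{(\gamma_t,t):\gamma\in G,\ 0<t<1\}$, and let $\Omega_x$ be its section at $x$. Define the continuous function $\ell$ on $\Omega$ by $\ell(\gamma_t,t)=|\gamma|$.

For fixed $x$, the function $\Phi(x,t)$ is concave in the variable $t^{1-q}$. By (2.2), $(t\ell(x,t))^q$ is a supergradient of it when $t\in\Omega_x$. So $t\ell(x,t)$ is nondecreasing on $\Omega_x$. By time reversal, $(1-t)\ell(x,t)$ is nonincreasing. In particular, $\ell(x,\cdot)$ is locally Lipschitz on $\Omega_x$.

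Call $(x,t)\in\Omega$ *regular* if $t$ is not isolated in $\Omega_x$ and this concave function is twice differentiable there. For each $x$, this holds for almost every $t\in\Omega_x$. At a regular point, $\Phi(x,\cdot)$ has a second-order Taylor expansion, the derivative $z=\partial_t\log\ell$ exists along $\Omega_x$, and
$$\partial_t\Phi=(1-q)\ell^q,\qquad\partial_t^2\Phi=-q(q-1)\ell^qz,\qquad-\frac1t\le z\le\frac1{1-t}. \tag{5.1}$$

Call a time $t$ *good* if both of the following hold:

* $(x,t)$ is regular for $m$-almost every $x\in e_tG$;
* $t$ is a Lebesgue point of the $L^1(m)$-valued maps $t\mapsto\mathbf 1_\Omega(\cdot,t)$ and $t\mapsto(z\mathbf 1_\Omega)(\cdot,t)$.

Almost every time is good. Fix a good reference time $r\in(0,1)$. For $t\le r$, define
$$w=\big(1-(r-t)z\big)\mathbf 1_\Omega,\qquad\omega_t=w(\cdot,t)\,m,\qquad c(x,t)=\Phi(x,t)+(r-t)\ell(x,t)^q .$$
By (5.1), at regular points
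$$\frac{1-r}{1-t}\le w\le\frac rt,\qquad\partial_tc=-q\ell^qw .$$

By (2.2), $c(\gamma_t,t)$ is constant along each $\gamma\in G$, equal to $c(\gamma):=\Phi(\gamma_r,r)$. For each value $c$, put
$$G_c=\{\gamma\in G:c(\gamma)=c\},\qquad u_c=-d(\cdot,e_rG_c).$$

**Lemma 8.**

(a) *Let $\gamma\in G$ and $s<t<r$, with $(\gamma_s,s)$ and $(\gamma_t,t)$ regular. Then, for $\lambda=(t-s)/(r-s)$,*
$$\frac1{w(\gamma_t,t)}\ge\frac{1-\lambda}{w(\gamma_s,s)}+\lambda .$$

(b) *For $\gamma\in G_c$ and $0<t<r$, we have $u_c(\gamma_t)=-(r-t)|\gamma|$. Suppose that $\gamma,\gamma'\in G_c$, that $s,t\in(0,r)$, and that*
$$d(\gamma_s,\gamma'_t)=u_c(\gamma'_t)-u_c(\gamma_s).$$
*Then $|\gamma|=|\gamma'|$ and $s\le t$. Moreover, inserting any geodesic between $\gamma|_{[0,s]}$ and $\gamma'|_{[t,1]}$ gives a member of $G_c$.*

(c) *The map $(x,t)\mapsto(x,c(x,t))$ is injective on $\Omega\cap\{t<r\}$. It sends $q\ell^qw\,dm\,dt$ to the restriction of $dm\,dc$ to its image.*

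*Proof.* (a) Write $z_s,z_t,w_s,w_t$ for the values along $\gamma$, and put $\Delta=t-s$. By (2.1) and (2.2), the function
$$(s',t')\mapsto(t'-s')^{1-q}d(\gamma_s,\gamma_t)^q-\Phi(\gamma_t,t')+\Phi(\gamma_s,s')$$
has a minimum at $(s,t)$. Its Hessian there is
$$q(q-1)|\gamma|^q\begin{pmatrix}\Delta^{-1}-z_s&-\Delta^{-1}\\-\Delta^{-1}&\Delta^{-1}+z_t\end{pmatrix}.$$
The determinant is nonnegative, so $z_t-z_s\ge\Delta z_sz_t$. This is equivalent to $z_t/w_t\ge z_s/w_s$. The claim now follows from $1/w_t=1+(r-t)z_t/w_t$.

(b) For $\gamma,\gamma'\in G_c$, (2.1) gives $d(\gamma_t,\gamma'_r)\ge(r-t)|\gamma|$, with equality when $\gamma'=\gamma$. This proves the formula for $u_c$.

Under the further hypothesis,
$$d(\gamma_s,\gamma'_r)\le d(\gamma_s,\gamma'_t)+(r-t)|\gamma'|=(r-s)|\gamma|.$$
So equality holds in (2.1) between $(\gamma_s,s)$ and $(\gamma'_r,r)$, and the path through $\gamma'_t$ is a geodesic. By Lemma 1, the spliced curve belongs to $G_c$. It has constant speed, which gives the remaining assertions.

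(c) Injectivity is the case $\gamma_s=\gamma'_t$ of (b). The rest is the one-dimensional area formula on each $\Omega_x$. ∎

### The inequality

Let $t_0<t<t_1\le r$ be good times. Put $\Delta=t_1-t_0$, $\lambda=(t-t_0)/\Delta$, and
$$M_\ell(a_0,a_1)=\big(\sigma^{1-\lambda}_{K,n}(\Delta\ell)\,a_0^{1/n}+\sigma^\lambda_{K,n}(\Delta\ell)\,a_1^{1/n}\big)^n .$$

**Proposition 9.** *Let $G'=\{\gamma\in G:\gamma_{t_0}\in A',\ \gamma_{t_1}\in B'\}$, with $A',B'$ compact. Let $\Pi\neq0$ be a plan on $G'$ with $a_i\Pi_{t_i}\le\omega_{t_i}$ for constants $a_0,a_1>0$. Then*
$$\omega_t(e_tG')\ge|\Pi|\min_{\gamma\in G'}M_{|\gamma|}(a_0,a_1).$$

*Proof.* **Step 1: reduction to transports that are optimal for every exponent.** Assume for now that $\Delta$ is so small that all coefficients below are finite. Fix $\alpha_0,\alpha_1>0$ with $(1-\lambda)\alpha_0+\lambda\alpha_1=1$. We show that
$$\omega_t(e_tG')\ge|\Pi|\,C,\qquad C=\min_{\gamma\in G'}\Big(\sigma^{1-\lambda}_{K,N}(\Delta|\gamma|)(\alpha_0a_0)^{1/N}+\sigma^\lambda_{K,N}(\Delta|\gamma|)(\alpha_1a_1)^{1/N}\Big)^N. \tag{5.2}$$

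Regularize $\Pi$ on $[t_0,t_1]$, and let $\rho_s$ be a jointly measurable version of its densities. Fix $\varepsilon>0$ and let $\delta>0$ be small. Put $\ell_k=k\delta^2$ and $I_k=[\ell_k,\ell_{k+1})$.

For $\gamma\in G'$ with $|\gamma|\in I_k$, and for $\xi\in[0,1]$, define times $s_i=s_i(\gamma,\xi)$ by
$$\begin{aligned}(r-s_0)|\gamma|&=\big(r-t_0-\alpha_0\delta(1+\xi)\big)\ell_k,\\(r-s_1)|\gamma|&=\big(r-t_1+\alpha_1\delta(2-\xi)\big)\ell_k.\end{aligned} \tag{5.3}$$
Since $\ell_k/|\gamma|=1+O(\delta^2)$, we have
$$t_0<s_0<s_1<t_1,\qquad s_i=t_i+O(\delta),\qquad\partial_\xi s_i=\alpha_i\delta\,(1+O(\delta^2)).$$
All the times $(1-\lambda)s_0+\lambda s_1$ lie in one closed interval $W_\delta$. It has length $\delta+O(\delta^2)$ and lies within $O(\delta)$ of $t$.

Discard the pairs $(\gamma,\xi)$ for which
$$a_i\rho_{s_i}(\gamma_{s_i})>(1+\varepsilon)\,w(\gamma_{s_i},s_i)\qquad\text{for }i=0\text{ or }i=1.$$
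Their measure under $\Pi\otimes d\xi$ is at most
$$\sum_{i=0,1}\frac{C_\varepsilon}\delta\int_{\substack{s\in[t_0,t_1]\\|s-t_i|\le O(\delta)}}\big\|(a_i\rho_s-w(\cdot,s))_+\big\|_{L^1(m)}\,ds .$$
This tends to $0$ with $\delta$, because $\rho_s\to\rho_{t_i}$ in $L^1$, the time $t_i$ is good, and $a_i\rho_{t_i}\le w(\cdot,t_i)$.

Let $Q_k$ be the restriction of $\Pi\otimes d\xi$ to the remaining pairs with $|\gamma|\in I_k$. For small $\delta$, its image under $(\gamma,\xi)\mapsto(\gamma_{s_i},s_i)$ is at most
$$\frac{1+2\varepsilon}{\alpha_ia_i\delta}\,\mathbf 1_{\{\ell\in I_k\}}\,w\,dm\,ds .$$
By Lemma 8(c), its image under $(\gamma,\xi)\mapsto(\gamma_{s_i},c(\gamma))$ is then at most $V_i^{-1}dm\,dc$, where
$$V_i=\frac{q\ell_k^q\,\delta\,\alpha_ia_i}{1+2\varepsilon}.$$
We can therefore disintegrate $Q_k=\int Q_{k,c}\,dc$ according to the value of $c(\gamma)$. For almost every $c$, the image $\mu_i$ of $Q_{k,c}$ under $(\gamma,\xi)\mapsto\gamma_{s_i}$ satisfies $V_i\mu_i\le m$.

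Let $H_{k,c}$ be the $\sigma$-compact set of all segments $\gamma|_{[s_0(\gamma,\xi),s_1(\gamma,\xi)]}$ with $\gamma\in G'\cap G_c$, $|\gamma|\in I_k$ and $\xi\in[0,1]$. We claim that $H_{k,c}$ carries every $p$-optimal plan from $\mu_0$ to $\mu_1$.

Along each of these segments, $u_c$ increases at unit speed. By (5.3), its values at the two ends are increasing affine functions of $\xi$ alone. So Lemma 2 applies. Almost every geodesic of a $p$-optimal plan therefore joins points $\gamma_{s_0(\gamma,\xi)}$ and $\gamma'_{s_1(\gamma',\xi)}$ with the *same* $\xi$, and its length equals the increment of $u_c$. By Lemma 8(b), it can be spliced with $\gamma$ and $\gamma'$. The spliced curve agrees with $\gamma$ at $t_0$ and with $\gamma'$ at $t_1$, so it lies in $G'\cap G_c$. This proves the claim.

Now $\mathsf B_p$ gives, uniformly in $k$ and $c$,
$$m(e_\lambda H_{k,c})\ge\frac{q\ell_k^q\delta}{1+2\varepsilon}\,(C-o(1))\,|Q_{k,c}|.$$
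On the other hand, Lemma 8(c) gives
$$\int m(e_\lambda H_{k,c})\,dc\le q\ell_{k+1}^q\int_{W_\delta}\omega_s\big(e_sG'\cap\{\ell(\cdot,s)\in I_k\}\big)\,ds .$$
Combine the two inequalities, divide by $q\ell_k^q\delta$, and sum over $k$. The sets on the right are disjoint for different $k$, so
$$\liminf_{\delta\to0}\frac1\delta\int_{W_\delta}\omega_s(e_sG')\,ds\ge\frac{C|\Pi|}{1+2\varepsilon}.$$
The left side is at most $\omega_t(e_tG')$. This is because $t$ is good and the compact sets $e_sG'$ converge to $e_tG'$ as $s\to t$. Letting $\varepsilon\to0$ proves (5.2).

**Step 2: short intervals.** The minimum in (5.2) is attained at an extreme length that does not depend on $\alpha_0,\alpha_1$. Optimizing by (1.3) gives the inequality of the proposition with $\sigma^\lambda_{K,n}$ replaced by
$$\tilde\sigma^\lambda=\lambda\,(\sigma^\lambda_{K,N}/\lambda)^{N/n},$$
and likewise for $1-\lambda$. Uniformly in $\lambda$, both $n\log(\tilde\sigma^\lambda(\theta)/\lambda)$ and $n\log(\sigma^\lambda_{K,n}(\theta)/\lambda)$ have the expansion
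$$(1-\lambda^2)\big(K\theta^2/6+O(\theta^4)\big).$$
This is the comparison of coefficients used in [BS].

Fix $\kappa<\min_{G'}K|\gamma|^2$. It follows that, when $\Delta$ is small enough,
$$\omega_t(e_tG')\ge|\Pi|\big(\sigma^{1-\lambda}_{\kappa,n}(\Delta)\,a_0^{1/n}+\sigma^\lambda_{\kappa,n}(\Delta)\,a_1^{1/n}\big)^n. \tag{5.4}$$
The required smallness depends only on $K$, $N$, $\kappa$ and the bounds on the lengths in $G'$.

**Step 3: arbitrary intervals.** Now let $\Delta$ be arbitrary. Take $\kappa<\min_{G'}K|\gamma|^2$ with $\kappa\Delta^2<n\pi^2$. Choose a fine grid of good times $t_0=s_0<\dots<s_k=t_1$ that contains $t$.

Call a vector $v\in[0,\infty)^{k+1}$ *feasible* if $v_0=a_0^{1/n}$, $v_k=a_1^{1/n}$, and some plan $\Pi'$ on $G'$ of mass $|\Pi|$ satisfies $v_j^n\,\Pi'_{s_j}\le\omega_{s_j}$ for all $j$. The feasible vectors form a compact set. Regularizing with $t_*$ off the grid gives a feasible vector with positive entries. Choose a feasible $v$ above it that is maximal for the coordinatewise order.

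Let $0<j<k$. Inequality (5.4) verifies the hypothesis of Lemma 4, with constant $J$, on the restriction of $G'$ to $[s_{j-1},s_{j+1}]$. Rerouting on that interval changes no grid marginal except the one at $s_j$. So maximality forces
$$v_j\ge\sigma^{1-\lambda_j}_{\kappa,n}(\Delta_j)\,v_{j-1}+\sigma^{\lambda_j}_{\kappa,n}(\Delta_j)\,v_{j+1},$$
where $\Delta_j=s_{j+1}-s_{j-1}$ and $\lambda_j=(s_j-s_{j-1})/\Delta_j$.

Let $Y>0$ solve $Y''+\frac\kappa nY=0$ on $[t_0,t_1]$, with boundary values $v_0$ and $v_k$. It satisfies the same relations with equality. Thus $v_j/Y(s_j)$ is at least a convex combination, with positive weights, of the two neighbouring ratios. By the discrete minimum principle, $v_j\ge Y(s_j)$ for all $j$.

Hence $\omega_t(e_tG')\ge|\Pi|\,Y(t)^n$. Letting $\kappa$ increase to its supremum finishes the proof, including the case of infinite coefficients. ∎

Proposition 9 implies
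$$K\,d(x,y)^2\le n\pi^2\qquad\text{for all }x,y\in X.$$
Otherwise, regularize a $q$-optimal plan between the uniform measures on small balls around $x$ and $y$. Taking $t_0$ near $0$ and $t_1=r$ near $1$ would give $\omega_t(X)=\infty$. Since $\Delta<1$, it follows that $M_\ell$ is always finite.

**Corollary 10.** *Suppose that $N\ge2$, or that $X$ is non-branching. Let $\Pi$ be a plan on $G$. Let $a_0,a_1$ be Borel functions bounded away from $0$ and $\infty$, with $a_i\Pi_{t_i}\le\omega_{t_i}$. Then $\Pi$ can be rerouted on $[t_0,t_1]$ so that*
$$\Big(M_{|\gamma|}\big(a_0(\gamma_{t_0}),a_1(\gamma_{t_1})\big)\,\Pi\Big)_t\le\omega_t .$$

*Proof.* By Lemma 4, it suffices to check (2.3) on the restricted web. Up to an arbitrarily small mass, split the plan according to finitely many disjoint short compact intervals of lengths. The corresponding sets of time-$t$ points are disjoint, so we may treat each piece separately.

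If $N\ge2$, then $M_\ell$ is concave. On each piece, Proposition 9 and Lemma 5 give (2.3) with $M_{|\gamma|}$ replaced by its minimum over the interval of lengths. Add these inequalities and refine the splitting.

If $X$ is non-branching, Lemma 1 shows that $\gamma_t$ determines $\gamma\in G$. Split further, according to disjoint compact sets on which $a_0$, respectively $a_1$, is almost constant. The sets of time-$t$ points remain disjoint, and Proposition 9 applies directly to each piece. ∎

## 6. Proof of Theorem A

We first show that $\mathsf B_p(K,N)$ implies $\mathsf{LV}_q(K,N)$ for every $q$. In Steps 1–3 we assume that $N\ge2$ or that $X$ is non-branching.

It suffices to prove (1.1) for the functions $F(v)=\min(v,k)$ with $k>0$. Every admissible $F$ is, on $(0,\infty)$, an increasing limit of positive combinations of these. For such $F$, define
$$\mathcal F(\mu)=\int\min(\rho^{1-1/N},k\rho)\,dm,\qquad\mu=\rho m+\mu^{\mathrm{sing}}.$$
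This functional is weakly upper semicontinuous. Indeed,
$$k\mu(X)-\mathcal F(\mu)=\int(k\rho-\rho^{1-1/N})_+\,dm+k\mu^{\mathrm{sing}}(X)$$
is a nonnegative convex integral functional with its recession term.

It is enough to obtain (1.1) with $\mathcal F(\Pi_t)$ on the left. Dividing by $k$ and letting $k\to0$ then shows that $\Pi_t\ll m$.

**Step 1: finitely many times.** Let $\Pi$ be a probability plan on a set $G$ as in §5, with bounded end densities. Regularize it on $[0,1]$ with $t_*=1/2$, and denote its densities by $\rho_t$.

Fix $\varepsilon>0$ and good times $s=t_0<t_1<\dots<t_L<r$, with $s<1/4$ and $r>3/4$. Use $r$ as the reference time, so that $\omega_r=m|_{e_rG}$. Put
$$J_s=\frac1{\rho_s+\varepsilon},\qquad J_r=\frac1{\rho_r+\varepsilon}.$$

We reroute successively on $[t_0,r]$, $[t_1,r]$, and so on. At the same time we construct random points $x_i,y_i$ and random weights $h_i$, bounded away from $0$ and $\infty$. The point $x_i$ will have the time-$t_i$ marginal of the current plan as its law, and
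$$\mathbb E[h_i\mid x_i]\,\operatorname{law}(x_i)\le\omega_{t_i}. \tag{6.1}$$

Start with $x_0\sim\Pi_s$ and $h_0=w(x_0,s)J_s(x_0)$. Given stage $i$, apply Corollary 10 at the times $t_i<t_{i+1}<r$, with $a_0(x)=\mathbb E[h_i\mid x_i=x]$ and $a_1=J_r$. Sample $(x_{i+1},y_{i+1})$ from the rerouted law of $(\gamma_{t_{i+1}},\gamma_r)$ given $\gamma_{t_i}=x_i$, conditionally independently of the earlier variables. Put
$$h_{i+1}=M_\ell\big(h_i,J_r(y_{i+1})\big).$$
Here $\ell=\ell(x_i,t_i)$ is the same random number at every stage.

If $N\ge2$, concavity of $M_\ell$ and Jensen's inequality give (6.1) at stage $i+1$. If $X$ is non-branching, then $h_i$ is a function of $x_i$, and (6.1) is immediate.

The recursion for $h_i^{1/n}$ is linear. It is the recursion satisfied by the solutions of $Y''+\frac{K\ell^2}nY=0$. Hence, with $\lambda=(t_i-s)/(r-s)$ and $\theta=(r-s)\ell$,
$$h_i^{1/n}=\sigma^{1-\lambda}_{K,n}(\theta)\,h_0^{1/n}+\sigma^\lambda_{K,n}(\theta)\sum_{j=1}^i\kappa_{ij}(\ell)\,J_r(y_j)^{1/n},$$
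where the coefficients $\kappa_{ij}(\ell)$ are positive and sum to $1$ over $j$.

By splicing, $x_0$ and $x_i$ lie on a common member of $G$ at the times $s$ and $t_i$. Both points are almost surely regular. So Lemma 8(a) gives
$$\frac1{w(x_i,t_i)}\ge\frac{1-\lambda}{w(x_0,s)}+\lambda\sum_j\kappa_{ij}(\ell).$$
Put $\widehat J_i=h_i/w(x_i,t_i)$. Hölder's inequality, applied to the last two displays, yields
$$\widehat J_i^{1/N}\ge\tau^{1-\lambda}(\theta)\,J_s(x_0)^{1/N}+\tau^\lambda(\theta)\sum_j\kappa_{ij}(\ell)\,J_r(y_j)^{1/N}.$$

Let $\Pi'$ be the final plan, so that $\Pi'_{t_i}=\operatorname{law}(x_i)$ for every $i$. By (6.1), the density of $\Pi'_{t_i}$ is at most $1/\mathbb E[\widehat J_i\mid x_i]$. Jensen's inequality therefore gives
$$\mathcal F(\Pi'_{t_i})\ge\mathbb E\,F(\widehat J_i^{1/N}).$$
Each $y_j$ has law $\Pi_r$ and determines $\ell$. So $(\ell,y_j)$ has the law of $(|\gamma|,\gamma_r)$ under $\Pi$. Using concavity of $F$, and writing $\theta=(r-s)|\gamma|$, we obtain
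$$\mathcal F(\Pi'_{t_i})\ge\int\Big[(1-\vartheta)F\Big(\frac{\tau^{1-\lambda}(\theta)}{1-\vartheta}J_s(\gamma_s)^{1/N}\Big)+\vartheta F\Big(\frac{\tau^\lambda(\theta)}\vartheta J_r(\gamma_r)^{1/N}\Big)\Big]d\Pi. \tag{6.2}$$
The plan $\Pi'$ does not depend on $i$, $F$ or $\vartheta$.

**Step 2: all times.** Let $\varepsilon\to0$, $s\to0$ and $r\to1$, and let the mesh of the grid tend to $0$. A subsequence of the plans $\Pi'$ converges weakly to a plan $\Pi^\infty$ on $G$. All these plans have the same laws of $(|\gamma|,\gamma_0)$ and of $(|\gamma|,\gamma_1)$ as $\Pi$.

The densities $\rho_s$ are uniformly bounded and converge to $\rho_0$ in $L^1(m)$. Approximating $\rho_0$ by continuous functions shows that $\rho_s(\gamma_s)\to\rho_0(\gamma_0)$ in $L^1(\Pi)$. Similarly, $\rho_r(\gamma_r)\to\rho_1(\gamma_1)$.

Given $t\in(0,1)$, take grid times $t_i\to t$ in (6.2). Upper semicontinuity on the left and bounded convergence on the right give (1.1) for $\Pi^\infty$. By scaling, the same holds for plans of any finite mass.

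**Step 3: general marginals.** Take a $q$-optimal plan between $\rho_0m$ and $\rho_1m$, and fix $o\in X$. Restrict the plan to the geodesics that satisfy
$$d(o,\gamma_i)\le j,\quad\rho_i(\gamma_i)\le j\quad(i=0,1),\qquad|\gamma|\notin(0,1/j).$$
The restricted plan lives on a web. Its part of length zero satisfies (1.1) by concavity. Replace the other part, within the same web, by the plan from Step 2.

The two parts are mutually singular at interior times, because $\gamma_t$ determines the length. The right side of (1.1) is nonincreasing in the end densities. So their sum $\Pi^j$ is a $q$-optimal plan that satisfies (1.1) with the original $\rho_0,\rho_1$ on the right.

The end marginals of $\Pi^j$ increase to $\rho_0m$ and $\rho_1m$. Since $X$ is proper, a subsequence of $(\Pi^j)$ converges weakly. The limit is $q$-optimal by lower semicontinuity of the cost. It satisfies (1.1), by upper semicontinuity on the left and Lusin's theorem on the right. This proves $\mathsf{LV}_q(K,N)$.

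**Step 4: the range $1<N<2$.** We show that $X$ is then automatically non-branching, so that Steps 1–3 apply.

By monotonicity of power means and of $(\sigma^t_{K,N}/t)^N$, the condition $\mathsf B_p(K,N)$ implies $\mathsf B_p(K,2)$. By the case already proved, $X$ satisfies $\mathsf{LV}_2(K,2)$, and hence $\mathsf{CD}(K,2)$ by Step 5 below. So $X$ is locally doubling and supports a local Poincaré inequality ([St], [R1]).

By Cheeger's theorem [Ch], $X$ is covered up to a null set by differentiability charts. On each chart, the minimal weak upper gradient of a function is a norm of its differential. By [DMR], a chart of dimension $k$ pushes $m$ forward to a measure that is absolutely continuous on $\mathbb R^k$. Hence $k\le\dim_HX$ for every chart of positive measure.

Apply (1.2) to a unit ball and a ball shrinking to its centre. This shows that balls of small radius $\varrho$ have measure at least $c\varrho^N$, locally uniformly. Thus $\dim_HX\le N<2$, and all charts have dimension at most one.

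Every norm in dimension one is Euclidean. So $X$ is infinitesimally Hilbertian, which means that it is an $\mathsf{RCD}(K,2)$ space. Such spaces are non-branching by Deng's theorem [De].

**Step 5: the other conditions.** Take $F(v)=v^{N/N'}$ and $\vartheta=t$ in (1.1). Since $(\tau^t_{K,N}/t)^N$ is nonincreasing in $N$, this gives $\mathsf{CD}_q(K,N)$. That in turn implies $\mathsf{CD}^*_q(K,N)$.

For $\mathsf{CD}^e_q$, take $F(v)=\log(1+v/\varepsilon)$, add $\log\varepsilon$ to both sides, and let $\varepsilon\to0$. This gives (1.1) with $F=\log$. The limit is justified because the negative part of the entropy is finite: the marginals have finite first moments, and volume growth is at most exponential under $\mathsf{CD}(K,N)$ [St].

Using $\tau\ge\sigma_{K,N}$ and convexity of $\log\sigma^t_{K,N}(\theta)$ in $\theta^2$, we get
$$\log U_t\ge(1-\vartheta)\log\frac{\sigma^{1-t}_{K,N}(\Theta)U_0}{1-\vartheta}+\vartheta\log\frac{\sigma^t_{K,N}(\Theta)U_1}{\vartheta}.$$
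Maximizing over $\vartheta$ gives $\mathsf{CD}^e_q(K,N)$.

Each of the conditions with exponent $p$ implies $\mathsf B_p(K,N)$, as noted in §1. This completes the proof of Theorem A. ∎
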